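\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\ud}{\,\mathrm d}
\numberwithin{equation}{section}

\title{Integrable orbit equivalence inside a Kakutani class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare two restricted orbit equivalences of free ergodic $\Z^d$-actions. Integrable orbit
equivalence is known to imply Kakutani equivalence, and for $d\geq 2$ it is flexible enough to
destroy discrete spectrum and mixing. We show that the converse implication fails in every
dimension and in every class: each even Kakutani class contains continuum many actions, no two of
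which are integrably orbit equivalent. These actions can be taken $\varphi$-integrably orbit
equivalent to a given one, for any prescribed sublinear $\varphi$. We also prove that neither
integrable nor bounded orbit equivalence can be classified by countable structures on any even
Kakutani class.
\end{abstract}

\maketitle

\section{Introduction}

All free ergodic probability preserving actions of $\Z^d$ are orbit equivalent \cite{Dye,OW}, so an
orbit equivalence carries dynamical information only if its cocycles are restricted. For a free
action $S$ and two points $x,y$ of the same orbit, let $S(x,y)\in\Z^d$ be the vector that moves $x$
to $y$. One possible restriction concerns neighbouring points: an orbit equivalence $\theta$ from
$S$ to $T$ is integrable if
\[
\int|T(\theta x,\theta S^{e_i}x)|\ud\mu(x)<\infty,\qquad i=1,\dots,d,
\]
and the same holds for $\theta^{-1}$. It is bounded if all these integrands are bounded. Another
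restriction, which goes back to \cite{Kat} and \cite{dJR}, concerns distant points: $\theta$ is an
even Kakutani equivalence if, off sets of small measure,
\[
T(\theta x,\theta y)=S(x,y)+o(|S(x,y)|).
\]

For $d=1$ these two notions are far apart. By Belinskaya's theorem \cite{Bel}, integrably orbit
equivalent transformations are conjugate up to a flip (see \cite{Slu} for flows), while a single
even Kakutani class contains all odometers and all irrational rotations \cite{ORW}. For $d\geq 2$
there is no such rigidity. Fieldsteel and Friedman \cite{FF} proved that even bounded orbit
equivalence fails to preserve discrete spectrum, mixing and the $K$ property. On the other side,
Austin \cite[Theorem B]{Aus} proved that integrable orbit equivalence implies Kakutani equivalence,
in the general form of \cite{dJR} which allows a linear change of coordinates. In particular it
preserves entropy; see \cite{KL} for an extension, and \cite{KKVW} for recent work on Kakutani
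equivalence in higher rank.

This raises the question whether, for $d\geq2$, integrable orbit equivalence retains anything beyond
the Kakutani class. To our knowledge this has been open, even for bounded orbit equivalence: we know
of no earlier pair of evenly Kakutani equivalent $\Z^d$-actions, $d\ge2$, that was shown not to be
boundedly orbit equivalent.

Our first result, Theorem~\ref{thm:family}, is a construction. Given any free ergodic action $S$ and
any sublinear function $\varphi$, we define a continuous family $(T_a)_{a\in\R^{\N}}$ of actions
with the same orbits as $S$, such that the identity map is both an even Kakutani equivalence and a
$\varphi$-integrable orbit equivalence from $S$ to $T_a$. Our main result, Theorem~\ref{thm:main},
says that for every action $R$ the set
\begin{equation}\label{eq:intro}
\{a\in\R^{\N}:\ T_a\text{ is integrably orbit equivalent to }R\}
\end{equation}
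is meager and contains only countably many points of $\{0,1\}^{\N}$. The same is true if finite
chains of integrable orbit equivalences are allowed. Hence \emph{every even Kakutani class contains
continuum many actions, no two of which are integrably orbit equivalent}. Since $\varphi$ is
arbitrary, the theorem also shows that in every dimension, and at every action, integrability is
strictly stronger than any sublinear moment condition. For $d=1$ this last statement is the
optimality of Belinskaya's theorem, proved in \cite{CJLT,Cor,CP}.

The two equivalences differ in the way they treat volume. Both are Lipschitz along orbits off a set
of measure $\delta$. For an integrable cocycle the maximal inequality gives a Lipschitz constant of
order $1/\delta$, whereas Kakutani equivalence imposes no rate. We show that an injective map of
$\Z^d$ which obeys a prescribed rate cannot follow a strict contraction, however slight, on a set of
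positive density through too many scales (Lemma~\ref{lem:volume}). In $T_a$, the cubes of the $k$-th
Rokhlin tower carry one fixed random pattern, dilated by factors close to $1$, and the factors used
at level $k-1$ are the colours of the pattern at level $k$. Kakutani equivalence does not see these
dilations. An integrable orbit equivalence which respects them at one level has to align the
patterns at the next level, and then Lemma~\ref{lem:volume} forces it to respect the dilations there
as well.

Several ingredients have a history. Lipschitz bounds on sublevel sets of a maximal function are
classical for Sobolev functions \cite{AF,Haj}. New actions are obtained by permuting Rokhlin towers
in \cite{FF}, and permutations governed by the next level appear in Correia's odomutants \cite{Cor}.
Inductive lower bounds for the matching of blocks originate in \cite{Fel,ORW}, where they separate
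Kakutani classes; here all the blocks have to stay in one class. The use of volume is reminiscent of
the separated nets of \cite{BK,McM}, although we do not use their arguments. The last step is a
separability argument of the kind used in \cite{Hj2}. It is indirect, and we do not extract a
numerical invariant from it.

The paper is arranged as follows. Section~\ref{sec:oe} contains the definitions and the Lipschitz
estimate for integrable cocycles. In Section~\ref{sec:family} we prove two combinatorial lemmas and
construct the actions $T_a$. Section~\ref{sec:main} contains the proof of the assertion about
\eqref{eq:intro}. In Section~\ref{sec:ex} we apply it to discrete spectrum, Bernoulli shifts and
stable orbit equivalence, and we rule out a classification by countable structures.

\section{Orbit Equivalences}\label{sec:oe}

We fix $d\geq1$ and write $|\cdot|$ for the supremum norm on $\R^d$, $e_1,\dots,e_d$ for the standard
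basis and $\#E$ for the cardinality of $E$. The letter $C$ denotes constants that depend only on $d$.
An \emph{action} is a free, ergodic, measure preserving action of $\Z^d$ on a standard nonatomic
probability space. Null sets are discarded without comment. If $y=S^nx$ we put $S(x,y):=n$.

Let $R$ and $T$ be actions on $(Z,\nu)$ and $(X,\mu)$. An \emph{orbit equivalence} from $R$ to $T$ is
an isomorphism of measure spaces $\theta\colon Z\to X$ which maps orbits onto orbits.

\begin{defi}[Integrability]
Let $\varphi\colon[0,\infty)\to[0,\infty)$ be nondecreasing. The orbit equivalence $\theta$ is
$\varphi$-integrable if the functions
\[
z\mapsto\varphi(|T(\theta z,\theta R^{e_i}z)|),\qquad
x\mapsto\varphi(|R(\theta^{-1}x,\theta^{-1}T^{e_i}x)|)
\]
are integrable for $i=1,\dots,d$. It is integrable if this holds for $\varphi(t)=t$. We call
$\varphi$ sublinear if $\varphi(t)/t\to0$ as $t\to\infty$.
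\end{defi}

\begin{defi}[Even Kakutani equivalence, \cite{dJR}]
The orbit equivalence $\theta$ is an even Kakutani equivalence if for every $\varepsilon>0$ there are
$L>0$ and $G\subset Z$, with $\nu(G)>1-\varepsilon$, such that
\[
|T(\theta z,\theta z')-R(z,z')|\leq\varepsilon|R(z,z')|
\]
whenever $z,z'\in G$ lie in the same orbit and $|R(z,z')|>L$.
\end{defi}

It is not clear from the definition that integrable orbit equivalence is transitive. We therefore
work with a weaker notion, which is stable under composition.

\begin{defi}[Polynomial equivalence]
We say that $\theta$ is $\Lambda$-bi-Lipschitz on $G\subset Z$ if
\[
\Lambda^{-1}|R(z,z')|\leq|T(\theta z,\theta z')|\leq\Lambda|R(z,z')|
\]
for all $z,z'\in G$ in the same orbit. We say that $\theta$ has order $K\in\N$ if, for every
$\delta\in(0,1/2]$, it is $\delta^{-K}$-bi-Lipschitz on a set of measure at least $1-\delta$. Two
actions are polynomially equivalent if there is an orbit equivalence of finite order between them.
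\end{defi}

If $\theta$ has order $K$, then so has $\theta^{-1}$. Since $\delta/2\geq\delta^2$, the composition
of orbit equivalences of orders $K$ and $K'$ has order $2(K+K')$. Thus polynomial equivalence is an
equivalence relation.

The next proposition is a discrete form of a well known estimate for Sobolev functions
\cite{AF,Haj}, and we include its short proof.

\begin{prop}\label{prop:lusin}
Every integrable orbit equivalence has finite order. Consequently, actions joined by a finite chain
of integrable orbit equivalences are polynomially equivalent.
\end{prop}

\begin{proof}
Given $u\colon\Z^d\to\R^d$, let $g(n):=\sum_i|u(n+e_i)-u(n)|$. Let $u_r(n)$ and $g_r(n)$ be the means
of $u$ and $g$ on the cube $\{n':|n'-n|\leq r\}$, and set $Mg(n):=\sup_{r\geq0}g_r(n)$. By changing
one coordinate at a time, we see that the mean of $|u(n')-u(n'')|$ over all pairs of points of this
cube is at most $Crg_r(n)$. Hence
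\[
|u_r(n)-u_{\lfloor r/2\rfloor}(n)|\leq CrMg(n),\qquad
|u_{2r}(n)-u_r(n')|\leq CrMg(n)\quad\text{if }|n'-n|\leq r.
\]
Iteration of the first inequality gives $|u(n)-u_r(n)|\leq CrMg(n)$. Combining this with the second
one, for $r=|n-n'|$, we get
\begin{equation}\label{eq:pointwise}
|u(n)-u(n')|\leq C|n-n'|\,(Mg(n)+Mg(n')).
\end{equation}

Now let $\theta$ be integrable and take $u(n):=T(\theta z,\theta R^nz)$. Then $g(n)=\gamma(R^nz)$,
where $\gamma(z):=\sum_i|T(\theta z,\theta R^{e_i}z)|$ belongs to $L^1(\nu)$. Therefore
$Mg(n)=\gamma^*(R^nz)$, where $\gamma^*$ is the ergodic maximal function of $\gamma$ over centred
cubes. Wiener's maximal inequality \cite[Chapter 6]{Kre} states that
$\nu\{\gamma^*>\lambda\}\leq C\|\gamma\|_1/\lambda$. By \eqref{eq:pointwise}, $\theta$ is Lipschitz
along orbits with constant $C\|\gamma\|_1/\delta$ on a set of measure at least $1-\delta/2$. The same
argument applies to $\theta^{-1}$. As $\delta\leq1/2$, both constants are at most $\delta^{-K}$ for
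some $K$ independent of $\delta$.
\end{proof}

\section{Stretched Actions}\label{sec:family}

In this section we construct the family $(T_a)$. Its parameters are dictated by two lemmas about the
lattice $\Z^d$. The first one provides patterns that a Lipschitz map can match with themselves
essentially only by the identity.

\begin{lem}[Rigid colourings]\label{lem:colour}
For every $L\in\N$ and $\eta\in(0,1)$ there is $N=N(L,\eta)\in\N$ with the following property. For
every $q\in\N$, the cube $Q=\{0,\dots,q-1\}^d$ has a colouring $c\colon Q\to\{0,\dots,N-1\}$ such
that, whenever $F\subset Q$ and $f\colon F\to Q$ is an $L$-Lipschitz map with
\[
f(p)\neq p,\qquad c(f(p))=c(p)\qquad\text{for all }p\in F,
\]
we have $\#F\leq\eta q^d$.
\end{lem}

\begin{proof}
An $L$-Lipschitz map $f\colon F\to Q$ extends to an $L$-Lipschitz map $Q\to Q$: extend its $i$-th
component by $p\mapsto\min_{p'\in F}(f_i(p')+L|p-p'|)$ and truncate at $q-1$. Following a spanning
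tree of $Q$, we see that there are at most $q^d(2L+1)^{dq^d}$ such extensions. So the number of pairs
$(F,f)$ is at most $(4(2L+1)^d)^{q^d}$.

Choose the colours independently and uniformly, and fix a pair $(F,f)$ such that $f$ has no fixed
point and $\#F>\eta q^d$. The graph with edges $\{p,f(p)\}$, $p\in F$, has a vertex set $V\supset F$,
and each of its components has at least two vertices. The probability that $c$ is constant on every
component is therefore at most $N^{-\#V/2}\leq N^{-\eta q^d/2}$. If $N^{\eta/2}>4(2L+1)^d$, then with
positive probability this happens for no such pair.
\end{proof}

The second lemma contains the volume obstruction. Notice that the exceptional set allowed in (a) is
small compared with the rate $\kappa$ of contraction, while the set $E$ may be very porous.

\begin{lem}[No contraction]\label{lem:volume}
For all $\Lambda\in\N$, $\kappa\in(0,1/2]$ and $\eta\in(0,1)$ there is
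$\bar q=\bar q(\Lambda,\kappa,\eta)\in\N$ with the following property. Let $s,\ell\in\N$ satisfy
$\ell\geq\bar qs$, let $\rho\in[1/2,1-\kappa]$, let $u\colon\Z^d\to\Z^d$ be injective and let
$E\subset H\subset\Z^d$. Assume that
\begin{itemize}
\item[(a)] $u$ is $\Lambda$-Lipschitz on $H$, and $\#\{n\notin H:|n|\leq4\ell\}\leq\kappa\eta\ell^d/2$;
\item[(b)] $|n|\leq3\ell$ and $|u(n)-\rho n|\leq4s$ for all $n\in E$.
\end{itemize}
Then $\#E\leq\eta\ell^d$.
\end{lem}

\begin{proof}
Choose $J\in\N$ with $(1+\kappa/2)^J\eta\geq9^d$ and put $\bar q:=(11\Lambda)^J$. Suppose that
$\#E>\eta\ell^d$. For $r\in\N$ let $E_r$ be the set of lattice points at distance at most $r$ from
$E$. Then $\#E_r$ is the Lebesgue measure of $E+[-r-\frac12,r+\frac12]^d$.

Let $s\leq r\leq\ell$. Since $E_r\subset[-4\ell,4\ell]^d$, condition (a) gives
\[
\#(E_r\cap H)\geq\#E_r-\kappa\eta\ell^d/2\geq(1-\kappa/2)\,\#E_r.
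\]
If $n\in E_r\cap H$ and $n_0\in E$ satisfy $|n-n_0|\leq r$, then $|u(n)-\rho n_0|\leq\Lambda r+4s$.
Since $(\Lambda r+4s+\frac12)/\rho\leq11\Lambda r$, the unit cube centred at $u(n)$ is contained in
\[
\rho\,\bigl(E+[-11\Lambda r,11\Lambda r]^d\bigr).
\]
These unit cubes have disjoint interiors, because $u$ is injective. Hence
\[
\#(E_r\cap H)\leq\rho^d\,\#E_{11\Lambda r}\leq(1-\kappa)\,\#E_{11\Lambda r}.
\]
The two estimates yield $\#E_{11\Lambda r}\geq(1+\kappa/2)\#E_r$. Applying this $J$ times, starting
from $r=s$, we obtain $\#E_{\bar qs}>(9\ell)^d$. This is impossible, since
$E_{\bar qs}\subset[-4\ell,4\ell]^d$.
\end{proof}

From now on we fix an action $S$ on $(X,\mu)$ and a nondecreasing sublinear function $\varphi$. We
write $B(x,r):=\{S^nx:|n|\leq r\}$. For $k\geq1$ define
\begin{gather*}
\Lambda_k:=2^{k^2},\qquad\eta_k:=2^{-k}(10\Lambda_k)^{-d},\qquad
N_k:=N(6\Lambda_k,\eta_k),\qquad m_k:=2N_{k+1},\\
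\kappa_k:=\frac{4^{-k}}{2m_k},\qquad\delta_k:=2^{-k}\kappa_k\eta_k,\qquad
\Lambda_k':=\lceil\delta_k^{-k}\rceil,\qquad
q_k:=\max\{2^k,\bar q(\Lambda_k',\kappa_k,\eta_k)\}.
\end{gather*}
Let $Q_k:=\{0,\dots,q_k-1\}^d$, and let $c_k\colon Q_k\to\{0,\dots,N_k-1\}$ be given by
Lemma~\ref{lem:colour}. Starting from $\ell_0:=1$, we then choose integers $t_k$ recursively and set
\[
s_k:=4^km_kt_k,\qquad\ell_k:=q_k(s_k+m_kt_k)=(1+4^{-k})q_ks_k.
\]
We take $t_k$ so large that
\begin{equation}\label{eq:growth}
t_k\geq10\ell_{k-1},\qquad(1+\varphi(5\ell_k))\,\ell_{k-1}\leq2^{-k}t_k.
\end{equation}
This is possible because $\varphi$ is sublinear and $\ell_k/t_k$ does not depend on $t_k$.

We divide the cube $I_k:=\{0,\dots,\ell_k-1\}^d$ into cubes of side $t_k$, called \emph{bricks}. The
\emph{cell} of index $p\in Q_k$ is the set $s_kp+\{0,\dots,s_k-1\}^d$, which is a union of bricks.
Let $0\leq j<m_k$. If each cell is translated by $jt_kp$, where $p$ is its index, we obtain disjoint
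unions of bricks contained in $I_k$. Hence there is a permutation $\sigma_{k,j}$ of $I_k$ which
translates every brick onto a brick and satisfies
\[
\sigma_{k,j}(n)=n+jt_kp\qquad\text{for $n$ in the cell of index $p$.}
\]

By the Rokhlin lemma for $\Z^d$ \cite{KW}, there is $B_k\subset X$ such that the sets $S^nB_k$,
$n\in I_k$, are disjoint and their union $U_k$ has measure at least $1-2^{-k}$. No relation between
different towers is required. A \emph{$k$-cube} is a set $\{S^nw:n\in I_k\}$ with base point
$w\in B_k$. It inherits $k$-bricks and $k$-cells from $I_k$. If $x$ lies in a $k$-cell, we denote the
index of that cell by $p_k(x)$. The \emph{colour} of a $k$-cube with base point $w$ is
$c_{k+1}(p_{k+1}(w))$ if $w$ lies in a $(k+1)$-cell, and $0$ otherwise. Finally, we fix a measurable
function $\omega_k\colon B_k\to[0,1)$ with uniform distribution and put
$\psi(t):=\max\{0,\min\{t,1\}\}$.

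\begin{defi}[Stretching maps]
Let $a\in\R^{\N}$. On a $k$-cube with base point $w$ and colour $c$ we set
\[
j_{a,k}:=\begin{cases}2c+1&\text{if }\omega_k(w)<\psi(a_k),\\ 2c&\text{otherwise,}\end{cases}
\qquad g_{a,k}(S^nw):=S^{\sigma_{k,j}(n)}w\quad\text{with }j=j_{a,k}.
\]
Outside $U_k$ we set $j_{a,k}:=0$ and $g_{a,k}:=\mathrm{id}$. The stretching factor is
$\lambda_{a,k}:=1+j_{a,k}t_k/s_k$.
\end{defi}

Thus $0\leq j_{a,k}<m_k$ and $1\leq\lambda_{a,k}\leq1+4^{-k}$. Distinct stretching factors of level
$k$ differ by at least $2\kappa_k$. The map $g_{a,k}$ preserves $\mu$ and every orbit, and it moves
points by less than $\ell_k$. Let
\[
\Phi_{a,k}:=g_{a,k}\circ\dots\circ g_{a,1},\qquad\Phi_{a,0}:=\mathrm{id},\qquad
T_{a,k}^n:=\Phi_{a,k}^{-1}S^n\Phi_{a,k}.
\]
Then $T_{a,k}(x,y)=S(\Phi_{a,k}x,\Phi_{a,k}y)$, and by \eqref{eq:growth}
\begin{equation}\label{eq:move}
|S(x,\Phi_{a,k}x)|\leq2\ell_k,\qquad|T_{a,k}(x,y)-S(x,y)|\leq4\ell_k.
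\end{equation}

We call $x$ \emph{$k$-central} if $B(x,2^{-k}s_k)$ is contained in a $k$-cell and $B(x,2^{-k}\ell_k)$
is contained in a $k$-cube. Let $X_k$ be the set of points which are $m$-central for all $m\geq k$.
This set does not depend on $a$, and
\begin{equation}\label{eq:central}
\mu(X\setminus X_k)\leq C2^{-k},\qquad2^{-k}s_k\geq10\ell_{k-1}.
\end{equation}

\begin{teo}[Stretched actions]\label{thm:family}
For every $a\in\R^{\N}$, the limit $T_a(x,y):=\lim_kT_{a,k}(x,y)$ defines an action $T_a$ with the
same orbits as $S$. Moreover:
\begin{itemize}
\item[(i)] If $x,y\in X_k$ lie in the same orbit, then
\begin{equation}\label{eq:far}
|T_a(x,y)-S(x,y)|\leq4\ell_{k-1}+2^{2-k}|S(x,y)|.
\end{equation}
If they lie in the same $k$-cube, then
\begin{equation}\label{eq:near}
\bigl|T_a(x,y)-\lambda_{a,k}(x)\,s_k\,(p_k(y)-p_k(x))\bigr|\leq2s_k.
\end{equation}
\item[(ii)] The identity is an even Kakutani equivalence and a $\varphi$-integrable orbit equivalence
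from $S$ to $T_a$.
\item[(iii)] For each $n\in\Z^d$, the map $a\mapsto T_a^n$ is continuous from the product topology to
the uniform metric $d_u(f,g):=\mu\{f\neq g\}$. If $\sum_k|a_k-b_k|<\infty$, then $T_a$ and $T_b$ are
conjugate.
\end{itemize}
\end{teo}

\begin{proof}
The proof has three steps.

\smallskip
\textbf{Step 1.} \textit{The limit exists, and the identity is $\varphi$-integrable.}
\smallskip

Let $Y_m$ be the set of $x$ such that $B(x,10\ell_{m-1})$ meets some $m$-brick without being
contained in it. Such a point is within distance $10\ell_{m-1}$ of the boundary of that brick, so
$\mu(Y_m)\leq C\ell_{m-1}/t_m$. By \eqref{eq:growth},
\begin{equation}\label{eq:sum}
\sum_m(1+\varphi(5\ell_m))\,\mu(Y_m)<\infty.
\end{equation}
In particular, for almost every $x$ there is a largest $m$ with $x\in Y_m$. We denote it by
$\tau(x)$, with $\tau(x):=0$ if there is none. The function $\tau$ does not depend on $a$.

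If $x\notin Y_m$, then $g_{a,m}$ acts on $B(x,10\ell_{m-1})$ as a translation. If in addition
$|S(x,y)|\leq8\ell_{m-1}$, then by \eqref{eq:move} this ball contains $\Phi_{a,m-1}x$ and
$\Phi_{a,m-1}y$, so that $T_{a,m}(x,y)=T_{a,m-1}(x,y)$. Therefore the limit exists, and
\begin{equation}\label{eq:stable}
T_a(x,y)=T_{a,k}(x,y)\qquad\text{if }k\geq\tau(x)\text{ and }|S(x,y)|\leq8\ell_k.
\end{equation}
The identity $T_a(x,y)+T_a(y,z)=T_a(x,z)$ and the injectivity of $y\mapsto T_a(x,y)$ pass to the
limit. If $k\geq\tau(x)$ and $|n|\leq\ell_k$, then $y:=T_{a,k}^nx$ satisfies $|S(x,y)|\leq5\ell_k$,
so $T_a(x,y)=n$ by \eqref{eq:stable}. Hence $y\mapsto T_a(x,y)$ is a bijection from the orbit of $x$
onto $\Z^d$. We obtain a free $\Z^d$-action $T_a$ with the same orbits as $S$, which is therefore
measure preserving and ergodic. It satisfies
\begin{equation}\label{eq:stable2}
T_a^nx=T_{a,k}^nx\qquad\text{if }k\geq\tau(x)\text{ and }|n|\leq\ell_k.
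\end{equation}
Taking $k=\tau(x)$ in \eqref{eq:stable} and \eqref{eq:stable2}, we find that $|T_a(x,S^{e_i}x)|$ and
$|S(x,T_a^{e_i}x)|$ are at most $5\ell_{\tau(x)}$. By \eqref{eq:sum}, the identity is
$\varphi$-integrable.

\smallskip
\textbf{Step 2.} \textit{The estimates in {\rm(i)} hold, and the identity is an even Kakutani
equivalence.}
\smallskip

Let $x\in X_k$ and $m\geq k$. By \eqref{eq:move} and \eqref{eq:central}, the point $\Phi_{a,m-1}x$
lies in the same $m$-cell as $x$. Thus $g_{a,m}$ translates it by
$v_m(x):=j_{a,m}(x)t_mp_m(x)$. For $x,y\in X_k$ in the same orbit this gives
\begin{equation}\label{eq:series}
T_a(x,y)=T_{a,k-1}(x,y)+\sum_{m\geq k}(v_m(y)-v_m(x)).
\end{equation}
We claim that $|v_m(y)-v_m(x)|\leq2^{1-m}|S(x,y)|$. If $x$ and $y$ are in the same $m$-cell, the left
hand side vanishes. If they are in different cells of the same $m$-cube, let
$D:=|p_m(y)-p_m(x)|\geq1$. Then
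\[
|S(x,y)|\geq\max\{2^{-m}s_m,(D-1)s_m\}\geq2^{-m-1}s_mD,\qquad|v_m(y)-v_m(x)|\leq4^{-m}s_mD.
\]
If they are in different $m$-cubes, then $|S(x,y)|\geq2^{-m}\ell_m$, while both $v_m(x)$ and $v_m(y)$
belong to $[0,4^{-m}\ell_m]^d$. This proves the claim, and \eqref{eq:far} follows from
\eqref{eq:series} and \eqref{eq:move}. In view of \eqref{eq:central}, inequality \eqref{eq:far} shows
that the identity is an even Kakutani equivalence.

Suppose now that $x,y$ lie in the same $k$-cube. Then $|S(x,y)|<\ell_k$, so they lie in the same
$m$-cell for all $m>k$, and only the term $m=k$ remains in the series \eqref{eq:series}. Since
\[
|T_{a,k-1}(x,y)-s_k(p_k(y)-p_k(x))|\leq4\ell_{k-1}+s_k\leq2s_k,
\]
we obtain \eqref{eq:near}.

\smallskip
\textbf{Step 3.} \textit{The dependence on $a$ is as stated in {\rm(iii)}.}
\smallskip

The metric $d_u$ on the group of measure preserving automorphisms is complete and bi-invariant. By
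construction $d_u(g_{a,k},g_{b,k})\leq|a_k-b_k|$, so $a\mapsto T_{a,k}^n$ is continuous. By
\eqref{eq:stable2}, $T_{a,k}^n\to T_a^n$ uniformly in $a$, which proves continuity. The maps
$\gamma_k:=\Phi_{b,k}^{-1}\Phi_{a,k}$ satisfy
\[
\gamma_kT_{a,k}^n=T_{b,k}^n\gamma_k,\qquad
d_u(\gamma_k,\gamma_{k-1})=d_u(g_{a,k},g_{b,k})\leq|a_k-b_k|.
\]
If $\sum_k|a_k-b_k|<\infty$, they converge to a conjugacy from $T_a$ to $T_b$.
\end{proof}

\section{Separation of Stretched Actions}\label{sec:main}

We keep the notation of the previous section. Our aim is the following theorem, which by
Proposition~\ref{prop:lusin} contains the assertion about \eqref{eq:intro}.

\begin{teo}[Splitting of Kakutani classes]\label{thm:main}
For every action $R$, the set
\[
\mathcal A_R:=\{a\in\R^{\N}:\ T_a\text{ is polynomially equivalent to }R\}
\]
is meager, and $\mathcal A_R\cap\{0,1\}^{\N}$ is countable. In particular, the even Kakutani class of
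$S$ contains continuum many actions, all $\varphi$-integrably orbit equivalent to $S$, no two of which
are joined by a finite chain of integrable orbit equivalences.
\end{teo}

The proof rests on the fact that agreement of the stretching factors propagates from one level to all
higher levels. Given an orbit equivalence $h$ from $T_a$ to $T_b$, we set
\begin{align*}
J_k&:=\{x:\ j_{a,k}(x)=j_{b,k}(hx)\},\\
A_k&:=\{x\in J_k:\ x\text{ and }hx\text{ lie in $k$-cells, and }p_k(x)=p_k(hx)\}.
\end{align*}

\begin{prop}\label{prop:propagate}
For every $K\in\N$ there is $k_0=k_0(K)\geq4$ such that, for all $a,b\in\R^{\N}$ and every orbit
equivalence $h$ of order $K$ from $T_a$ to $T_b$,
\[
\mu(A_k)\geq\mu(J_{k_0})-\tfrac18\qquad\text{for all }k>k_0.
\]
\end{prop}

\begin{proof}
We will show that
\begin{equation}\label{eq:onestep}
\mu(J_{k-1}\setminus A_k)\leq C2^{-k}\qquad\text{for all }k\geq\max\{K,4\}.
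\end{equation}
Since $A_k\subset J_k$, summing \eqref{eq:onestep} gives $\mu(A_k)\geq\mu(J_{k_0})-C2^{-k_0}$ for
$k>k_0\geq\max\{K,4\}$, and it is then enough to take $k_0$ large. We fix $k$ and drop it from
$\Lambda_k,\Lambda_k',\eta_k,\kappa_k,\delta_k,q_k,s_k,\ell_k$.

\smallskip
\textbf{Step 1.} \textit{We remove a set of measure $C2^{-k}$ and reduce to pairs of cubes.}
\smallskip

Since $k\geq K$, the map $h$ is $\Lambda$-bi-Lipschitz on a set $G$ with $\mu(G)\geq1-2^{-k}$, and
$\Lambda'$-bi-Lipschitz on a set $G'$ with $\mu(G')\geq1-\delta$. Let $W$ be the set of points
$x\in G\cap G'$ such that $x,hx\in X_{k-1}$ and
\begin{equation}\label{eq:density}
\begin{aligned}
\#\{n:|n|\leq4\ell,\ T_a^nx\notin G'\}&\leq\kappa\eta\ell^d/2,\\
\#\{n:|n|\leq4\ell,\ T_b^nhx\notin hG'\}&\leq\kappa\eta\ell^d/2.
\end{aligned}
\end{equation}
Each left hand side in \eqref{eq:density} has integral at most
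$(9\ell)^d\delta=9^d2^{-k}\kappa\eta\ell^d$. By Markov's inequality and \eqref{eq:central} we
therefore have $\mu(X\setminus W)\leq C2^{-k}$.

By \eqref{eq:near}, two points of $X_k$ in the same $k$-cube are at distance at most
$\ell+2s\leq3\ell$, both for $T_a$ and for $T_b$. Let $I$ be a $k$-cube and $x,y\in W\cap I$. Then
$|T_b(hx,hy)|\leq3\Lambda\ell$, and \eqref{eq:far} gives
\[
|S(hx,hy)|\leq2(3\Lambda\ell+4\ell_{k-1})\leq7\Lambda\ell.
\]
Since distinct $k$-cubes are disjoint, it follows that
\begin{equation}\label{eq:few}
h(W\cap I)\text{ meets at most $(10\Lambda)^d$ of the $k$-cubes.}
\end{equation}

Let $x\in W\cap J_{k-1}$. As $x$ is $k$-central, the base point of its $(k-1)$-cube lies in the same
$k$-cell as $x$. So the colour of that cube is $c_k(p_k(x))$, and the same applies to $hx$. The colour
is the integer part of half the value of $j_{a,k-1}$, respectively $j_{b,k-1}$. Therefore
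\begin{equation}\label{eq:samecolour}
c_k(p_k(x))=c_k(p_k(hx))\qquad\text{for all }x\in W\cap J_{k-1}.
\end{equation}
We now fix two $k$-cubes $I,I'$ and split the set $(W\cap J_{k-1}\cap I\cap h^{-1}I')\setminus A_k$
into the part $E_1$ where $p_k(hx)\neq p_k(x)$ and the part $E_2$ where $p_k(hx)=p_k(x)$. Let
$\lambda$ be the value of $\lambda_{a,k}$ on $I$ and $\lambda'$ the value of $\lambda_{b,k}$ on $I'$.
Both belong to $[1,2]$.

\smallskip
\textbf{Step 2.} \textit{We have $\#E_1\leq\eta\ell^d$.}
\smallskip

Let $F:=p_k(E_1)\subset Q_k$. For each $p\in F$ choose $x_p\in E_1$ with $p_k(x_p)=p$, and define
$f(p):=p_k(hx_p)$. Then $f(p)\neq p$, and $c_k(f(p))=c_k(p)$ by \eqref{eq:samecolour}. For distinct
$p,p'\in F$, inequality \eqref{eq:near} in $I$ gives $|T_a(x_p,x_{p'})|\leq4s|p-p'|$. Using
\eqref{eq:near} in $I'$ and the inclusion $W\subset G$, we get
\[
s|f(p)-f(p')|\leq|T_b(hx_p,hx_{p'})|+2s\leq6\Lambda s|p-p'|.
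\]
Thus $f$ is $6\Lambda$-Lipschitz, and Lemma~\ref{lem:colour} yields $\#F\leq\eta q^d$. Each cell has
$s^d$ points, so $\#E_1\leq\eta\ell^d$.

\smallskip
\textbf{Step 3.} \textit{We have $\#E_2\leq\eta\ell^d$.}
\smallskip

We may assume that $E_2$ contains a point $x_0$. Since $x_0\notin A_k$, we have $\lambda\neq\lambda'$,
and so $|\lambda-\lambda'|\geq2\kappa$. Define a bijection $u$ of $\Z^d$ and two sets $E\subset H$ by
\[
u(n):=T_b(hx_0,hT_a^nx_0),\qquad E:=\{n:T_a^nx_0\in E_2\},\qquad H:=\{n:T_a^nx_0\in G'\}.
\]
The map $u$ is $\Lambda'$-bi-Lipschitz on $H$. Let $n\in E$, $x:=T_a^nx_0$ and
$\xi:=p_k(x)-p_k(x_0)$. By the definition of $E_2$ we also have $\xi=p_k(hx)-p_k(hx_0)$. Hence
\eqref{eq:near}, applied in $I$ and in $I'$, gives
\[
|n-\lambda s\xi|\leq2s,\qquad|u(n)-\lambda's\xi|\leq2s,\qquad\max\{|n|,|u(n)|\}\leq3\ell.
\]
If $\lambda'<\lambda$, then $\rho:=\lambda'/\lambda$ belongs to $[1/2,1-\kappa]$ and
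$|u(n)-\rho n|\leq4s$ on $E$. Together with the first line of \eqref{eq:density} at $x_0$, and with
$\ell\geq qs\geq\bar q(\Lambda',\kappa,\eta)s$, this verifies the hypotheses of
Lemma~\ref{lem:volume}. So $\#E_2=\#E\leq\eta\ell^d$. If $\lambda'>\lambda$, we apply the same lemma
to $u^{-1}$, $u(E)$, $u(H)$ and $\rho:=\lambda/\lambda'$, using the second line of
\eqref{eq:density}.

\smallskip
By Steps 2 and 3 and by \eqref{eq:few}, every $k$-cube contains at most
$2(10\Lambda)^d\eta\ell^d=2^{1-k}\ell^d$ points of $(W\cap J_{k-1})\setminus A_k$. This set is
contained in $U_k$, so its measure is at most $2^{1-k}\ell^d\mu(B_k)\leq2^{1-k}$. Adding the measure
of $X\setminus W$, we obtain \eqref{eq:onestep}.
\end{proof}

To apply Proposition~\ref{prop:propagate} we need agreement at the single level $k_0$, and this is
supplied by separability.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R$ act on $(Z,\nu)$. For $K\in\N$, let $\mathcal A_{R,K}$ be the set of those $a$ for which
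there is an orbit equivalence of order $K$ from $R$ to $T_a$. It suffices to prove the two assertions
for each $\mathcal A_{R,K}$. Put $k_0:=k_0(4K)$. For each $a\in\mathcal A_{R,K}$ choose such an orbit
equivalence $\theta_a$, and set
\[
f_a:=j_{a,k_0}\circ\theta_a\colon Z\to\{0,\dots,m_{k_0}-1\}.
\]
The measurable functions from $Z$ to a finite set form a separable space for the distance
$\nu\{f\neq f'\}$. Hence $\mathcal A_{R,K}$ is a countable union of nonempty sets $\mathcal B$ such
that $\nu\{f_a\neq f_b\}\leq1/8$ for all $a,b\in\mathcal B$.

Fix such a set $\mathcal B$ and $a,b\in\mathcal B$. The map $h:=\theta_b\theta_a^{-1}$ is an orbit
equivalence of order $4K$ from $T_a$ to $T_b$, and $\mu(J_{k_0})=\nu\{f_a=f_b\}\geq7/8$. By
Proposition~\ref{prop:propagate}, $\mu(J_k)\geq3/4$ for all $k>k_0$. Now $j_{a,k}$ is odd on a set of
measure $\psi(a_k)\mu(U_k)$, while $j_{b,k}\circ h$ is odd on a set of measure $\psi(b_k)\mu(U_k)$.
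Since $\mu(U_k)\geq3/4$, we conclude that, for any fixed $a\in\mathcal B$,
\[
\mathcal B\subset\{b\in\R^{\N}:\ |\psi(b_k)-\psi(a_k)|\leq\tfrac13\ \text{ for all }k>k_0\}.
\]
The set on the right is closed. For each $k>k_0$ it excludes at least one of the values $b_k=0$ and
$b_k=1$. So it has empty interior and contains only finitely many points of $\{0,1\}^{\N}$. This
proves the assertions about $\mathcal A_R$.

It follows that the actions $T_a$, $a\in\{0,1\}^{\N}$, meet continuum many classes of polynomial
equivalence. Choosing one action from each of these classes, we get the last statement from
Theorem~\ref{thm:family}(ii) and Proposition~\ref{prop:lusin}.
\end{proof}

\section{Examples and Further Consequences}\label{sec:ex}

We now specialize Theorem~\ref{thm:main} to the best known Kakutani classes and draw two more general
conclusions from it.

\subsection{Discrete spectrum}

If $S$ is an odometer, then each $T_a$ is evenly Kakutani equivalent to an action with discrete
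spectrum. There are continuum many such actions, so Theorem~\ref{thm:main} alone does not prevent
$T_a$ from being integrably orbit equivalent to one of them. Proposition~\ref{prop:propagate} does,
for every $S$.

\begin{prop}
No $T_a$ is polynomially equivalent to an action with discrete spectrum.
\end{prop}

\begin{proof}
Suppose that $\theta$ is an orbit equivalence of order $K$ from such an action $R$ to $T_a$. By the
Halmos--von Neumann theorem, we may assume that $R$ acts by translations on a compact metrizable
abelian group $Z$ with Haar measure $\nu$. For $\zeta\in Z$, the translation by $\zeta$ commutes with
$R$. Hence $h_\zeta(x):=\theta(\theta^{-1}x+\zeta)$ is an orbit equivalence of order $4K$ from $T_a$
to itself.

Let $k_0:=k_0(4K)$. Translations are continuous in $L^1(\nu)$, so there is a neighbourhood $V$ of $0$
such that $\mu\{j_{a,k_0}=j_{a,k_0}\circ h_\zeta\}\geq7/8$ for all $\zeta\in V$. By
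Proposition~\ref{prop:propagate}, for $k>k_0$ and $\zeta\in V$ the points $\theta z$ and
$\theta(z+\zeta)$ lie in $k$-cells of the same index for a set of $z$ of measure at least $3/4$.
Integrating in $\zeta$ we obtain
\[
\tfrac34\,\nu(V)\leq\sum_{p\in Q_k}\mu\{p_k=p\}^2\leq q_k^{-d}.
\]
This fails for large $k$, because $\nu(V)>0$ and $q_k\geq2^k$.
\end{proof}

\subsection{Bernoulli shifts}

Let $S$ be a Bernoulli shift. Entropy is preserved by even Kakutani equivalence \cite{dJR} and by
integrable orbit equivalence \cite[Theorem A]{Aus}, and Bernoulli shifts of equal entropy are
conjugate \cite{OW}. Thus any Bernoulli shift that is integrably orbit equivalent to some $T_a$ is
conjugate to $S$. By Theorem~\ref{thm:main}, for all but countably many $a\in\{0,1\}^{\N}$ the action
$T_a$ is evenly Kakutani equivalent to a Bernoulli shift, but it is not integrably orbit equivalent
to any Bernoulli shift.

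\subsection{Stable orbit equivalence}

In \cite{Aus}, a stable orbit equivalence is called bounded if it is bi-Lipschitz along orbits on its
domain, and its compression is the ratio of the measures of its image and its domain. For $k\geq3$,
inequality \eqref{eq:far} shows that the identity from $S$ to $T_a$ is bi-Lipschitz on $X_k$. Hence
$S$ and $T_a$ admit bounded stable orbit equivalences of compression $1$, defined on sets of measure
arbitrarily close to $1$. By Theorem~\ref{thm:main}, this does not imply that they admit an
integrable orbit equivalence.

\subsection{Classification by countable structures}

We use the following case of Hjorth's turbulence theorem \cite[Chapter 3]{Hj}. Suppose that a Borel
map assigns a countable structure, in a fixed countable language, to each $a\in\R^{\N}$, and that the
structures assigned to $a$ and $b$ are isomorphic whenever $a-b\in\ell^1$. Then the map sends a
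comeager set into a single isomorphism class. Turbulence was applied to conjugacy of ergodic actions
in \cite{FW}. We give the space of actions on $(X,\mu)$ its usual weak topology.

\begin{cor}
Let $S$ be any action. There is no Borel assignment of countable structures to actions under which
two actions in the even Kakutani class of $S$ receive isomorphic structures exactly when they are
integrably orbit equivalent. The same holds for bounded orbit equivalence, and for the equivalence
relation generated by integrable orbit equivalence.
\end{cor}

\begin{proof}
Each of the three relations is implied by conjugacy and implies polynomial equivalence. Suppose that
such an assignment exists, and compose it with $a\mapsto T_a$. By Theorem~\ref{thm:family}(ii) and
(iii), the composition satisfies the hypotheses of Hjorth's theorem. So there is a comeager set of
parameters $a$ for which the actions $T_a$ are all polynomially equivalent to one another. This
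contradicts Theorem~\ref{thm:main}.
\end{proof}

\end{document}
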